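\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\W}{\mathcal W}
\newcommand{\HH}{\mathcal H}
\newcommand{\sT}{\mathsf T}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\un}{\mathbf 1}
\newcommand{\les}{\lesssim}
\newcommand{\rank}{\operatorname{rk}}

\begin{document}

\title[Carleson's theorem below $L_2$]{Carleson's theorem below $L_2$ for operator-valued functions and applications to quantum tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

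\begin{abstract}
We prove the noncommutative maximal inequality on $L_p$ for the partial Fourier sums of operator-valued functions when $7/4<p<\infty$. This includes the strong type $(2,2)$ estimate and a range of exponents below $2$. As an application, the cubic partial sums on every quantum torus converge bilaterally almost uniformly in the same range. The passage below $L_2$ is particular to the trigonometric system: we construct an operator-valued function which lies in $L_p$ for all $p<2$ and whose Walsh series diverges.
\end{abstract}

\maketitle

\section{Introduction and main results}

The subject of this paper is the pointwise convergence of noncommutative Fourier series. Thanks to noncommutative martingale inequalities \cite{PX,JX03} and to Mei's Hardy spaces \cite{Mei}, the part of harmonic analysis governed by square functions is well developed for operator-valued functions and on quantum tori; see in particular the work of Xia, Xiong and Xu \cite{XXX}. As these authors stress, the main obstacle to carrying over classical arguments is that a family of operators has no pointwise supremum. The theorem of Carleson \cite{Ca} and Hunt \cite{Hu} is a basic example. Its time-frequency proofs \cite{F73,LT00} select at each point a frequency where the partial sums are largest, and then sort tiles by comparing numbers. Neither step makes sense for operators.

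Noncommutative pointwise convergence has therefore been studied mostly for summation methods. Chen, Xu and Yin \cite{CXY} treated Fej\'er, Poisson and Bochner-Riesz means on quantum tori. Hong, Wang and Wang \cite{HWW} obtained general criteria for multipliers, and convergence of Dirichlet means along suitably chosen sequences of sets. The vector-valued Carleson theorem of Hyt\"onen and Lacey \cite{HL} is of a different nature: it controls the scalar function $\sup_N\|S_Nf(\cdot)\|_{L_p(\M)}$, and on a quantum torus it yields only convergence in norm. We know of no published noncommutative maximal inequality for the full sequence of partial sums.

We prove such an inequality for $p>7/4$. The main point is to cross the exponent $2$, where an obstruction appears that has no scalar counterpart. For scalar functions, Walsh series converge almost everywhere for all $p>1$, just as trigonometric series do \cite{Sj}. We will see that for operator-valued functions they may diverge for every $p<2$. So a proof below $L_2$ has to distinguish between the two systems. Our method does not reach $1<p\le7/4$, and we do not know whether the theorem holds there.

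We first fix the notation needed for the statements.

\subsection{Noncommutative $L_p$-spaces.}

Let $\M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$, and let $\|\cdot\|_p$ be the norm of $L_p(\M)$. Finite rows and columns are viewed as matrices over $\M$. Thus a row $(b_i)$ has norm $\|(\sum b_ib_i^*)^{1/2}\|_p$, and a column $(c_i)$ has norm $\|(\sum c_i^*c_i)^{1/2}\|_p$.

The maximal norm $\|(x_N)\|_{L_p(\ell_\infty)}$ of Pisier \cite{Pi} and Junge \cite{Ju} is the infimum of $\|a\|_{2p}\|b\|_{2p}$ over all factorizations $x_N=ay_Nb$ with contractions $y_N$. For $p>2$, the column norm $\|(x_N)\|_{L_p(\ell_\infty^c)}$ is the infimum of $\|b\|_p$ over all factorizations $x_N=y_Nb$ with contractions $y_N$. By duality \cite{Ju,JX07}, each of these norms equals
\begin{equation}\label{dual}
 \sup\Big\{\Big|\sum_i\tau(x_{N_i}b_ic_i)\Big|:\
 \|\mathrm{row}(b_i)\|_{p_2}\le1,\ \|\mathrm{column}(c_i)\|_{p_3}\le1\Big\}.
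\end{equation}
Here $(N_i)$ runs over finite families of indices, repetitions being allowed. One takes $(p_2,p_3)=(2p',2p')$ for the first norm and $(p_2,p_3)=(\frac{2p}{p-2},2)$ for the second.

A sequence $(x_N)$ tends to $x$ \emph{bilaterally almost uniformly} (b.a.u.) if for each $\e>0$ there is a projection $e$ with $\tau(1-e)<\e$ and $\|e(x_N-x)e\|_\infty\to0$. It does so \emph{almost uniformly} (a.u.) if one can arrange $\|(x_N-x)e\|_\infty\to0$. On a probability space, both notions reduce to almost everywhere convergence.

\subsection{Main results.}

Let $\N=L_\infty(\T^d)\overline\otimes\M$. For $f\in L_p(\N)$ set
$$S_Nf(z)=\sum_{m\in\Z^d,\ |m|_\infty\le N}\widehat f(m)z^m .$$

\begin{thm}\label{main}
Let $7/4<p<\infty$ and $f\in L_p(\N)$. Then
$$\|(S_Nf)_{N\ge0}\|_{L_p(\ell_\infty)}\le C_{p,d}\|f\|_p\,,$$
and $S_Nf\to f$ b.a.u. If $p>2$, the same inequality holds in $L_p(\ell^c_\infty)$, and $S_Nf\to f$ a.u.
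\end{thm}

The same statement holds on quantum tori (Theorem~\ref{quantum}). It should be compared with the following result, in which $\mathcal R$ is the hyperfinite $\mathrm{II}_1$ factor.

\begin{thm}\label{walsh}
There is a function belonging to $L_p(L_\infty[0,1)\overline\otimes\mathcal R)$ for all $p<2$ whose Walsh-Paley series does not converge b.a.u.
\end{thm}

Theorem~\ref{main} comes from a trilinear version of triangular truncation. A \emph{grading} of a von Neumann algebra is a family $(P_a)_{a\in\Z}$ of orthogonal projections with sum $1$, only finitely many of which are nonzero. Given three gradings $P^1,P^2,P^3$, which need not commute, put
$$\Lambda(x,y,z)=\sum_{a_1+a_2+a_3\ge0}\tau\big(P^1_{a_1}xP^2_{a_2}yP^3_{a_3}z\big).$$
Let $\mathfrak H$ be the open hexagon in the plane $\gamma_1+\gamma_2+\gamma_3=1$ whose vertices are the permutations of $(\frac12,\frac12,0)$ and $(\frac47,\frac3{14},\frac3{14})$.

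\begin{thm}\label{trilinear}
Let $(\frac1{p_1},\frac1{p_2},\frac1{p_3})\in\mathfrak H$. For any three gradings of a von Neumann algebra with a normal faithful finite trace,
$$|\Lambda(x,y,z)|\le C\|x\|_{p_1}\|y\|_{p_2}\|z\|_{p_3}\,,$$
where $C$ depends only on the exponents.
\end{thm}

\begin{rk}
The estimate of Section~\ref{size} is inspired by OpenAI's recent proof of the scalar $L^3$ bound for the triangular Hilbert transform \cite{OA1,OA2}. From that work we take the idea of attaching a trace functional to the two matrices which meet at a vertex of a cyclic product. We use a logarithmic determinant on frequency blocks in place of the cubic energy used there. The trace formulation, and its relation to Carleson's operator in a dyadic model, appear in \cite{KTZ}.

That estimate alone gives the range $2<p_1,p_2,p_3<\infty$. To go beyond it, we remove the large singular values of the blocks of $y$ and $z$, and treat the removed part by martingale methods in $L_s$ for large $s$. This plan follows Fefferman's decomposition by mass \cite{F73}. The language of size and energy, and the removal of exceptional sets, come from Lacey and Thiele \cite{LT97,LT00}.
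\end{rk}

Section~\ref{mart} collects the martingale estimates. Sections~\ref{size} and \ref{trees} deal with small and large singular values, respectively. Theorems~\ref{trilinear} and \ref{walsh} are proved in Sections~\ref{proof1} and \ref{proof2}. The last two sections contain the applications to tori, including Theorem~\ref{main}, and to quantum tori.

\section{Martingales and Carleson sequences}\label{mart}

In Sections~\ref{mart}--\ref{proof1}, $\A$ is a von Neumann algebra with a normal faithful finite trace $\tau$, not necessarily normalized. All filtrations are finite and are described by their trace preserving conditional expectations. We write $\rank x$ for the trace of the support of $|x|$, and $\mu_t(x)$ for the generalized singular numbers.

Constants implicit in $\les$ may depend on exponents and on a parameter $\e$ introduced later. They never depend on the algebra, the gradings or the length of a filtration. For an operator, a row or a column $Z$, we write
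$$Z\prec\nu\quad\text{if}\quad\|Z\|_s\les\nu\ \text{ for every }2\le s<\infty .$$
By H\"older's inequality, $Z\prec\nu$ and $Z'\prec\nu'$ imply $ZZ'\prec\nu\nu'$.

We will use the following known results.
\begin{enumerate}
\item[(T)] Let $(e_i)$ and $(f_j)$ be two finite families of orthogonal projections, and let $\alpha_i,\beta_j\in\mathbb R$. The triangular truncation $x\mapsto\sum_{\alpha_i\ge\beta_j}e_ixf_j$ is bounded on $L_s$ for $1<s<\infty$, with a bound depending only on $s$ \cite{DDPS}.
\item[(D)] If $b\ge0$ and $1<s<\infty$, there is $\bar b$ such that $\E_kb\le\bar b$ for all $k$ and $\|\bar b\|_s\les\|b\|_s$. If $b_k\ge0$ and $1\le s<\infty$, then $\|\sum\E_kb_k\|_s\les\|\sum b_k\|_s$ \cite{Ju}.
\item[(BG)] For $2\le s<\infty$, the row and the column of martingale differences of $x$ have $L_s$-norms $\les\|x\|_s$ \cite{PX}.
\item[(MO)] If $(\alpha_k)$ is positive and adapted, and $\E_j\sum_{k\ge j}\alpha_k\le c$ for all $j$, then $\|\sum\alpha_k\|_s\les\|c\|_s$ for $1<s<\infty$. This is the equality $L^c_{2s}\mathcal{MO}=\mathcal H^c_{2s}$ of \cite[Section~4]{JX03}, applied to the Rademacher series with coefficients $\alpha_k^{1/2}$.
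\item[(C)] If $(M_k)_{k\le n}$ is a positive submartingale and $\lambda>0$, there are decreasing adapted projections $q_k$ with $q_kM_kq_k\le\lambda$ and $\tau(1-q_n)\le\tau(M_n)/\lambda$. This is Cuculescu's construction $q_k=q_{k-1}\un_{[0,\lambda]}(q_{k-1}M_kq_{k-1})$ \cite{Cu}.
\end{enumerate}

\begin{lem}\label{garsia}
Let $(\alpha_k)$ be positive and adapted, with sum $A$. Assume that $\E_j\sum_{k\ge j}\alpha_k\le\beta+\E_jb$ for all $j$, where $\beta>0$ is a scalar and $b\ge0$. Then for $2<s<\infty$,
$$\|A\|_s\les\|b\|_s+\beta^{1-1/s}\|A\|_1^{1/s}.$$
\end{lem}

\begin{proof}
Take majorants $\bar b$ in $L_s$ and $\bar A$ in $L_2$ from (D). Fix $\eta>0$ and put $X=\beta+\bar b$, $Y=\eta+\bar A$. Each $Z=\E_j\sum_{k\ge j}\alpha_k$ satisfies $Z\le X$ and $Z\le Y$, so $Z^{1/2}(X^{-1}+Y^{-1})Z^{1/2}\le2$. Hence $Z\le c:=2(X^{-1}+Y^{-1})^{-1}$. Since $c\le2X$ and $c\le2Y$,
$$\mu_t(c)\le2\mu_t(\bar b)+2\min(\beta,\mu_t(\bar A))+2\eta .$$
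Apply (MO), let $\eta\to0$, and use H\"older's inequality:
$$\|A\|_s\les\|b\|_s+\beta^{1-2/s}\|A\|_2^{2/s}
\le\|b\|_s+\big(\beta^{1-1/s}\|A\|_1^{1/s}\big)^{\frac{s-2}{s-1}}\|A\|_s^{\frac1{s-1}}.$$
The last factor is absorbed by Young's inequality.
\end{proof}

For decreasing projections $(q_k)_{0\le k\le n}$ we always set $q_{-1}=1$, $q_{n+1}=0$ and $\pi_l=q_{l-1}-q_l$. Thus $q_k=\sum_{l>k}\pi_l$.

\begin{lem}\label{corner}
Let $\alpha_k\ge0$, and let $(q_k)$ be decreasing projections such that $q_k(\alpha_0+\dots+\alpha_k)q_k\le\lambda$ for all $k$. Then for $1\le s<\infty$,
$$\Big\|\sum_kq_k\alpha_kq_k\Big\|_s\les\lambda^{1-1/s}\Big(\sum_k\tau(\alpha_k)\Big)^{1/s}.$$
\end{lem}

\begin{proof}
The maps $\mathbb G_k(X)=q_kXq_k+\sum_{l\le k}\pi_lX\pi_l$ form a filtration when $k$ runs from $n$ down to $0$, and $(q_k\alpha_kq_k)$ is adapted to it. Moreover,
$$\mathbb G_k\sum_{j\le k}q_j\alpha_jq_j
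=q_k\Big(\sum_{j\le k}\alpha_j\Big)q_k+\sum_{l\le k}\pi_l\Big(\sum_{j<l}\alpha_j\Big)\pi_l\le\lambda ,$$
because $\pi_l\le q_{l-1}$. Lemma~\ref{garsia} gives the case $s>2$. The case $s=1$ is trivial, and H\"older's inequality gives the rest.
\end{proof}

The next lemma approximates a martingale uniformly by a sequence whose jumps factor through a row and a column.

\begin{lem}\label{lazy}
Let $N\prec\nu$ and $0<\delta\le1$. Then
$$\E_kN=r_k+\sum_{j\le k}w_jv_j\,,$$
where $\|r_k\|_\infty\le\delta\nu$, $\mathrm{row}(w_j)\prec\nu$ and $\mathrm{column}(v_j)\prec\delta^{-1}$.
\end{lem}

\begin{proof}
Let $\eta=\delta\nu$, and let $d_k$ be the martingale differences of $N$, with $d_0=\E_0N$. Starting from $r_{-1}=0$, define
$$g_k=r_{k-1}+d_k,\quad v_k=\un_{(\eta,\infty)}(|g_k|),\quad w_k=g_kv_k,\quad r_k=g_k-w_k .$$
The stated identity and the bound on $r_k$ are clear. We have
$$|g_k|^2=|w_k|^2+|r_k|^2,\qquad \E_{k-1}|g_k|^2=|r_{k-1}|^2+\E_{k-1}|d_k|^2\quad(k\ge1).$$
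By telescoping, $\sum\|w_k\|_2^2\le\|N\|_2^2$ and
$$\E_j\sum_{k\ge j}|w_k|^2\le|g_j|^2+\E_j\sum_{k>j}|d_k|^2\le2\eta^2+2\E_j\sum_k|d_k|^2 .$$
Lemma~\ref{garsia}, (BG) and H\"older's inequality give $\mathrm{column}(w_k)\prec\nu$. Since $v_k\le\eta^{-2}|w_k|^2$, this bounds the column $(v_k)$. The same construction applied to $N^*$ produces $(w_k^*)$, which bounds the row $(w_k)$.
\end{proof}

\section{Size and energy}\label{size}

After translating the indices of the three gradings, we may assume that they lie in $[0,2^n)$, and that $\Lambda$ is the sum over $a_1+a_2+a_3>m$ for an integer $m\ge0$. A dyadic interval of scale $k\ge0$ is a set $[j2^k,(j+1)2^k)\cap\Z$. Dyadic squares and cubes are products of such intervals of one scale, all contained in $[0,2^n)$. We put $P^v_I=\sum_{a\in I}P^v_a$.

Let $\lfloor a\rfloor_k=2^k\lfloor2^{-k}a\rfloor$, and let $\chi_k$ be the indicator function of
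$$\big\{(a_1,a_2,a_3):\ \lfloor a_1\rfloor_k+\lfloor a_2\rfloor_k+\lfloor a_3\rfloor_k\ge m+2^k\big\}.$$
Then $\chi_0$ is the symbol of $\Lambda$, the sequence $(\chi_k)$ decreases, and $\chi_n=0$ on $[0,2^n)^3$. Let $\W_k$ be the set of dyadic cubes of scale $k$ on which $\chi_k-\chi_{k+1}=1$, and let $\W=\bigcup_k\W_k$. Thus
$$\Lambda(x,y,z)=\sum_{k=0}^n\tau\big(x\,\HH_k(y,z)\big),\qquad
\HH_k(y,z)=\sum_{I_1\times I_2\times I_3\in\W_k}P^2_{I_2}yP^3_{I_3}zP^1_{I_1}.$$
Let $\mathcal U$ be the set of strict dyadic ancestors of cubes in $\W$. If $Q\in\mathcal U$ has scale $k$, the coordinates of its lowest corner add up to a multiple of $2^k$ in $(m-3\cdot2^k,m+2^k)$. Consequently,
\begin{equation}\label{four}
\text{at most four cubes of $\mathcal U$ have two prescribed sides.}
\end{equation}

We call the indices $v\in\Z/3\Z$ \emph{vertices}. At the vertex $v$ we have the filtration $\E^v_kX=\sum_IP^v_IXP^v_I$, where $I$ runs over the intervals of scale $k$. A \emph{stopping family} at $v$ is a decreasing sequence of projections $(q^v_k)_{0\le k\le n}$ adapted to this filtration. Since $q^v_k$ commutes with these $P^v_I$,
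\begin{equation}\label{module}
\HH_k(q^2_kyq^3_k,\,zq^1_k)=q^2_k\,\HH_k(y,\,q^3_kz)\,q^1_k .
\end{equation}

The $v$-th argument of $\Lambda$ is said to lie on \emph{edge} $v$. If $g$ lies on edge $v$, its block on a square $S=I\times J$ is $g_S=P^v_IgP^{v+1}_J$. A sequence $(g_k)_{-1\le k\le n}$ on an edge is \emph{shrinking} if
$$|(g_k)_S|^2\le|(g_{k-1})_S|^2\quad\text{and}\quad|(g_k)_S^*|^2\le|(g_{k-1})_S^*|^2$$
for all $k\ge0$ and all squares $S$ of scale $k$. Constant sequences are shrinking.

For the rest of this section, fix a stopping family $q^v$ at each vertex and a shrinking sequence $g^v$ on each edge. Let $\phi(t)=t/(1+t)$.

\begin{lem}\label{packing}
Fix $v$. For a square $S$ of scale $k$ put
$$X_S=q^v_k|(g^{v-1}_k)_S|^2q^v_k,\qquad Y_S=q^v_k|(g^v_k)_S^*|^2q^v_k .$$
Then
$$\sum_{I_1\times I_2\times I_3\in\W}\tau\big(\phi(X_{I_{v-1}\times I_v})\phi(Y_{I_v\times I_{v+1}})\big)
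\le9\big(\|g^{v-1}_{-1}\|_2^2+\|g^v_{-1}\|_2^2\big).$$
\end{lem}

\begin{proof}
For positive $X,Y$ let
$$L(X)=\tau\log(1+X),\qquad \mathcal I(X,Y)=L(X)+L(Y)-L(X+Y).$$
We have $1+X+Y=(1+X)(1-\phi(X)\phi(Y))(1+Y)$. By the multiplicativity of the Fuglede-Kadison determinant,
\begin{equation}\label{lower}
\mathcal I(X,Y)=\sum_{j\ge1}\frac1j\,\tau\big((\phi(X)\phi(Y))^j\big)\ge\tau\big(\phi(X)\phi(Y)\big)\ge0 .
\end{equation}
Next, $L(X_1+Z)-L(Z)=\int_0^1\tau(X_1(1+tX_1+Z)^{-1})\,dt$ decreases as $Z$ increases. Comparing $Z=Y$ with $Z=X_2+Y$, we get
\begin{equation}\label{submod}
\mathcal I(X_1,Y)+\mathcal I(X_2,Y)\le\mathcal I(X_1+X_2,Y)+\mathcal I(X_1,X_2).
\end{equation}

Let $Q=I_1\times I_2\times I_3$ be a dyadic cube of scale $k$. Write $S=I_{v-1}\times I_v$, $T=I_v\times I_{v+1}$ and $\mathcal I(Q)=\mathcal I(X_S,Y_T)$. Suppose $k\ge1$. Let $\bar X=\sum X_{S'}$ and $\bar Y=\sum Y_{T'}$, where $S'$ and $T'$ run over the four children of $S$ and $T$. The operator $X^+=q^v_{k-1}|(g^{v-1}_{k-1})_S|^2q^v_{k-1}$ satisfies $X_S\le q^v_kX^+q^v_k$ and $\E^v_{k-1}X^+=\bar X$, and similarly for $Y$. The functional $L$ is increasing, it does not increase under compression by a projection, and it does not decrease under a conditional expectation. Therefore
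$$L(X_S)\le L(\bar X),\quad L(Y_T)\le L(\bar Y),\quad L(X_S+Y_T)\le L(\bar X+\bar Y).$$
In particular, $\Delta_X(S):=\sum L(X_{S'})-L(X_S)\ge0$, the analogous quantity $\Delta_Y(T)$ is nonnegative, and
$$\mathcal I(\bar X,\bar Y)\le\mathcal I(Q)+\big[L(\bar X)-L(X_S)\big]+\big[L(\bar Y)-L(Y_T)\big].$$

Fix one half of $I_v$. Let $X_1,X_2$ and $Y_1,Y_2$ correspond to the children of $S$ and $T$ having this half as their side at the vertex $v$. Three applications of \eqref{submod} give
$$\sum_{i,j}\mathcal I(X_i,Y_j)\le\mathcal I(X_1+X_2,Y_1+Y_2)+2\mathcal I(X_1,X_2)+\mathcal I(Y_1,Y_2).$$
Operators attached to different halves have orthogonal supports. So, on adding over the two halves, the first terms on the right add up to $\mathcal I(\bar X,\bar Y)$, the terms $\mathcal I(X_1,X_2)$ add up to $\sum L(X_{S'})-L(\bar X)$, and similarly for $Y$. Altogether,
$$\sum_{Q'\text{ child of }Q}\mathcal I(Q')\le\mathcal I(Q)+2\Delta_X(S)+2\Delta_Y(T).$$
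Sum this over $Q\in\mathcal U$ and use \eqref{four}:
$$\sum_{Q\in\W}\mathcal I(Q)\le\mathcal I([0,2^n)^3)+8\sum_S\Delta_X(S)+8\sum_T\Delta_Y(T).$$
The sum over $S$ telescopes:
$$L(X_{[0,2^n)^2})+\sum_S\Delta_X(S)=\sum_{S\text{ of scale }0}L(X_S)\le\|g^{v-1}_{-1}\|_2^2 .$$
The sum over $T$ is treated in the same way. Since $\mathcal I(X,Y)\le L(X)$, the lemma follows from \eqref{lower}.
\end{proof}

For $Q=I_1\times I_2\times I_3\in\W_k$ put $x^v_Q=q^v_k(g^v_k)_{I_v\times I_{v+1}}q^{v+1}_k$. The \emph{size} and the \emph{energy} of edge $v$ are
$$\mathsf s_v=\sup_Q\|x^v_Q\|_\infty\quad\text{and}\quad\mathsf e_v=\|g^v_{-1}\|_2 .$$

\begin{prop}\label{sizeenergy}
We have
$$\sum_{Q\in\W}\big|\tau(x^1_Qx^2_Qx^3_Q)\big|\les
\mathsf s_1\mathsf e_2\mathsf e_3+\mathsf e_1\mathsf s_2\mathsf e_3+\mathsf e_1\mathsf e_2\mathsf s_3 .$$
\end{prop}

\begin{proof}
By homogeneity assume $\mathsf e_v=1$ for all $v$. Let $\lambda_j=2^{-j}\max_v\mathsf s_v$, and write $x^{[j]}=x\un_{[0,\lambda_j]}(|x|)$. Expand $\tau(x^1_Qx^2_Qx^3_Q)$ as the telescoping series formed from the traces $\tau((x^1_Q)^{[j]}(x^2_Q)^{[j]}(x^3_Q)^{[j]})$, $j\ge0$, changing one factor at a time. Level $j$ then consists of three terms of the form $\tau(ww'w'')$. Here $w,w',w''$ are spectral truncations of the three blocks in cyclic order, all have norm at most $\lambda=\lambda_j$, and $|w|\ge\lambda/2$ on its support.

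The generalized inverse $w^\dagger$ has norm at most $2/\lambda$, so
$$|\tau(ww'w'')|=|\tau(w^\dagger\cdot ww'\cdot w''w)|\le\lambda^{-1}\big(\|ww'\|_2^2+\|w''w\|_2^2\big).$$
Let $X,Y$ be the operators of Lemma~\ref{packing} attached to $Q$ at the vertex between $w$ and $w'$. Since $\phi$ is operator monotone, $w^*w\le2\lambda^2\phi(\lambda^{-2}X)$ and $w'w'^*\le2\lambda^2\phi(\lambda^{-2}Y)$. The lemma, applied to the sequences $\lambda^{-1}g^v$, gives $\sum_Q\|ww'\|_2^2\les\lambda^2$. The same holds for $w''w$. Thus level $j$ contributes $\les\lambda_j$, and we sum over $j$.
\end{proof}

\section{Trees}\label{trees}

We now remove the large singular values of the blocks of an operator. The removed pieces play the role of the trees of time-frequency analysis. Denote the scale of a square $S$ by $k(S)$, and the left and right supports of $w$ by $\mathsf l(w)$ and $\mathsf r(w)$.

\begin{lem}\label{decomp}
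Let $0<\e,\rho,\s\le1$, and let $y$ be a contraction on edge $v$ with $\rank y\le\rho$. Let $\bar q$ and $\bar q'$ be stopping families at $v$ and $v+1$. Then there are stopping families $q\le\bar q$ and $q'\le\bar q'$ with
$$\tau(\bar q_n-q_n)\le\e\rho/2,\qquad\tau(\bar q'_n-q'_n)\le\e\rho/2,$$
shrinking sequences $g^{(i)}$, $i\ge0$, and operators $w_{i,S}=(w_{i,S})_S$ with the following properties.
\begin{enumerate}[\rm i)]
\item For every $k$, with absolute convergence in $L_2$,
$$q_nyq'_n=\sum_ig^{(i)}_k+\sum_i\sum_{k(S)\le k}w_{i,S}\,.$$
\item $\|g^{(i)}_{-1}\|_2^2\le2^{-i}\rho$, and $\|(g^{(i)}_{k(S)})_S\|_\infty\le\s_i:=\s(i+1)^{-2}$ for all $S$.
\item For all stopping families $e\le q$ and $e'\le q'$, uniformly over finite sets of indices $(i,S)$,
\begin{align*}
\mathrm{row}\big(e_{k(S)}w_{i,S}\big)&\prec1,&\mathrm{column}\big(w_{i,S}e'_{k(S)}\big)&\prec1,\\
\mathrm{row}\big(e_{k(S)}\mathsf l(w_{i,S})\big)&\prec\s^{-1},&\mathrm{column}\big(\mathsf r(w_{i,S})e'_{k(S)}\big)&\prec\s^{-1}.
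\end{align*}
\end{enumerate}
\end{lem}

\begin{proof}
We construct stopping families $q^{(i)},q'^{(i)}$ by induction, starting from $q^{(0)}=\bar q$ and $q'^{(0)}=\bar q'$. Put $y_i=q^{(i)}_nyq'^{(i)}_n$ and $y_{-1}=0$. The induction hypothesis is $\|y_i-y_{i-1}\|_2^2\le2^{-i}\rho$, which holds for $i=0$.

Let $g^{(i)}_{-1}=y_i-y_{i-1}$. For $k=0,\dots,n$ and $S$ of scale $k$, set
$$w_{i,S}=(g^{(i)}_{k-1})_S\,\un_{(\s_i,\infty)}\big(|(g^{(i)}_{k-1})_S|\big),\qquad
g^{(i)}_k=g^{(i)}_{k-1}-\sum_{k(S)=k}w_{i,S}\,.$$
This sequence is shrinking and satisfies ii). By Pythagoras' theorem, $\sum_S\|w_{i,S}\|_2^2\le2^{-i}\rho$. The increasing sequences
$$\sum_{k(S)\le k}w_{i,S}w_{i,S}^*\quad\text{and}\quad\sum_{k(S)\le k}w_{i,S}^*w_{i,S}$$
are adapted at $v$ and $v+1$, respectively. Let $c$ and $c'$ be the stopping families given by (C) with $\lambda=4/\e$. Put $q^{(i+1)}_k=q^{(i)}_k\wedge c_k$ and $q'^{(i+1)}_k=q'^{(i)}_k\wedge c'_k$. Each of the two last projections loses trace at most $2^{-i-2}\e\rho$. As $y$ is a contraction, $\|y_{i+1}-y_i\|_2^2\le2^{-i-1}\rho$, which closes the induction.

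Let $q_k=\bigwedge_iq^{(i)}_k$ and $q'_k=\bigwedge_iq'^{(i)}_k$. The trace bounds follow, and so does i), since $y_i\to q_nyq'_n$ in $L_2$. For fixed $i$, Lemma~\ref{corner} applies to any $e\le c$ and gives
$$\Big\|\sum_Se_{k(S)}w_{i,S}w_{i,S}^*e_{k(S)}\Big\|_s\les2^{-i/s},\qquad1\le s<\infty .$$
Also $\mathsf l(w_{i,S})\le\s_i^{-2}w_{i,S}w_{i,S}^*$. Summing over $i$ proves the two row estimates. The column estimates are symmetric.
\end{proof}

For the rest of this section, fix stopping families $q^1,q^3$ and the following data. First, we have a finite set of indices $t$, each with a dyadic square $I_3(t)\times I_1(t)$ of scale $k(t)$ and with operators
$$C_t=q^3_{k(t)}P^3_{I_3(t)}C_t,\qquad D_t=D_tP^1_{I_1(t)} .$$
We assume $C=\mathrm{row}(C_t)\prec1$ and $D=\mathrm{column}(D_t)\prec\nu'$, and we put
$$h_k=\sum_{k(t)\le k}C_tD_t .$$
Second, we have a sequence $(b_k)$ on edge $2$ of one of two kinds:
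\begin{enumerate}[(a)]
\item $b_k=b$ is constant, and $b\prec\nu$.
\item $b_k=\sum_{k(u)\le k}A_uB_u$, where each index $u$ of a finite set has a square $I_2(u)\times I_3(u)$ of scale $k(u)$, and
$$A_u=P^2_{I_2(u)}A_u,\qquad B_u=B_uP^3_{I_3(u)}q^3_{k(u)} .$$
Here $A=\mathrm{row}(A_u)\prec\nu$ and $B=\mathrm{column}(B_u)\prec1$. In this case we set $b=AB\prec\nu$.
\end{enumerate}

Write $a_v(t)=\min I_v(t)$, and similarly for $u$. Let $\theta(t)=m-a_1(t)-a_3(t)$ and
$$\sT_{k,t}=\sum_a\chi_k(a_1(t),a,a_3(t))P^2_a .$$
These projections decrease in $k$ and vanish for $k\ge n$. Each corresponds to a half-line of indices. The half-line of $\sT_{0,t}$ is $\{a>\theta(t)\}$, and in general
\begin{equation}\label{halfline}
P^2_{[\theta(t)+2^{k+2},\infty)}\le\sT_{k,t}\le P^2_{[\theta(t)+2^k,\infty)} .
\end{equation}
Define a row $N=(N_t)$ by
$$N_t=\sum_{k\ge k(t)}(\sT_{k,t}-\sT_{k+1,t})\,b_kq^3_kC_t .$$
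If $k\ge k(t)$, then $\chi_k$ does not depend on $(a_3,a_1)\in I_3(t)\times I_1(t)$. Hence
\begin{equation}\label{partial}
\sum_{k<l}\HH_k(b_kq^3_k,h_k)=\sum_t(1-\sT_{l,t})N_tD_t\,,\qquad0\le l\le n+1 .
\end{equation}

\begin{lem}\label{row}
We have $N\prec\nu$.
\end{lem}

\begin{proof}
Write $q^3_k=1-\sum_{l\le k}\pi^3_l$. Note that $\pi^3_lC_t=0$ for $l\le k(t)$, and $B_u\pi^3_l=0$ for $l\le k(u)$. Summing over $k$, we obtain $N=N'-N''$, where
$$N''_t=\sum_{l\le n}\sT_{l,t}\,b\,\pi^3_lC_t\,,$$
and, in cases (a) and (b) respectively,
$$N'_t=\sT_{k(t),t}\,bC_t,\qquad N'_t=\sum_u\sT_{\max(k(u),k(t)),t}\,A_uB_uC_t .$$

In case (a), $N'$ is a triangular truncation of $bC$. In case (b), $N'$ is the product of $A$ and the matrix $(\kappa_{u,t}B_uC_t)$, where
$$\kappa_{u,t}=\chi_{\max(k(u),k(t))}\big(a_1(t),a_2(u),a_3(t)\big).$$
If $k(u)\le k(t)$, the condition $\kappa_{u,t}=1$ says that $a_2(u)$ is at least a number depending only on $t$. If $k(u)>k(t)$ and $B_uC_t\ne0$, then $I_3(t)\subset I_3(u)$, so $a_3(t)$ may be replaced by $a_3(u)$. The condition then says that $a_1(t)$ is at least a number depending only on $u$. Each of these two parts of the matrix is thus obtained from $BC$ by two triangular truncations. In both cases $N'\prec\nu$ by (T).

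We turn to $N''$. Let $J_l(t)$ be the dyadic interval of scale $l$ containing $\theta(t)$. Call two indices equivalent at scale $l$ if they have the same $J_l(t)$, $\lfloor a_1(t)\rfloor_l$ and $\lfloor a_3(t)\rfloor_l$. By \eqref{halfline},
$$\sT_{l,t}=\sT_{0,t}-\sT_{0,t}P^2_{J_l(t)}-\sum_{j=1}^4\epsilon_{j,l}(t)P^2_{J_l(t)+j2^l}\,,$$
where $\epsilon_{j,l}(t)\in\{0,1\}$ depends only on the class of $t$ at scale $l$. The first term contributes a triangular truncation of $b(1-q^3_n)C$. Put $\epsilon_{0,l}=1$. By (T) again, it remains to bound the rows
$$\Big(\sum_l\epsilon_{j,l}(t)P^2_{J_l(t)+j2^l}\,b\,\pi^3_lC_t\Big)_t\,,\qquad0\le j\le4 .$$
For a class $c$ at scale $l$, let $J(c)$ and $I_3(c)$ be the dyadic intervals of scale $l$ containing $\theta(t)$ and $a_3(t)$ for $t\in c$. Let $\un_c$ be the diagonal projection onto the indices in $c$. The above row equals
$$\sum_{l,c}F_{l,c}G_{l,c}\,,\qquad
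F_{l,c}=\epsilon_{j,l}(c)P^2_{J(c)+j2^l}\,b\,\pi^3_lP^3_{I_3(c)},\qquad G_{l,c}=\pi^3_lC\un_c .$$
At most three classes at scale $l$ have given $J(c)$ and $I_3(c)$. Therefore
$$\sum_{l,c}F_{l,c}F_{l,c}^*\le3\sum_l\E^2_l(b\pi^3_lb^*),\qquad
\sum_{l,c}G_{l,c}^*G_{l,c}=\sum_l\mathbb G_l(C^*\pi^3_lC),$$
where $\mathbb G_l(X)=\sum_c\un_cX\un_c$. The classes merge as $l$ grows, so $(\mathbb G_l)$ is a filtration. By (D), $\mathrm{row}(F_{l,c})\prec\nu$ and $\mathrm{column}(G_{l,c})\prec1$. This finishes the proof.
\end{proof}

\begin{prop}\label{high}
For every $0<\delta\le1$,
$$\sum_k\HH_k(b_kq^3_k,h_k)\,q^1_k=U+V\quad\text{with}\quad\|U\|_2\les\delta\nu\nu',\quad V\prec\delta^{-1}\nu\nu' .$$
\end{prop}

\begin{proof}
By \eqref{partial}, the left side is $\sum_{l=0}^{n+1}N^{(l)}D\pi^1_l$, where $N^{(l)}$ is the row $((1-\sT_{l,t})N_t)_t$. We compare $N^{(l)}$ with martingales by the usual one-third trick.

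Shift the dyadic intervals of scale $l$ by $s_l=\sum_{i<l,\ i\text{ even}}2^i$. The shifted partitions are nested, and $2^{-l}s_l\in[\frac14,\frac34]$ for $l\ge1$. Let $J'_l(t)$ be the shifted interval containing $\theta(t)$, and let $K_l(t)=J_l(t)\cup J'_l(t)$. Then $K_l(t)$ increases with $l$, lies in $(\theta(t)-2^l,\theta(t)+2^l)$, and contains every integer within $2^{l-2}$ of $\theta(t)$. Since $N_t=\sT_{0,t}N_t$, \eqref{halfline} gives
\begin{equation}\label{split}
N^{(l)}_t=P^2_{K_l(t)}N_t+(1-\sT_{l,t})\big(P^2_{K_{l+4}(t)}-P^2_{K_l(t)}\big)N_t .
\end{equation}

View $N$ as $\sum_tN_t\otimes e_{0t}$, where $0$ is an extra index. Grade this matrix algebra by the projections $P^2_a\otimes e_{00}+\sum_{\theta(t)=a}1\otimes e_{tt}$. The two systems of intervals define two commuting filtrations $(\E_l)$ and $(\E'_l)$, and $(\E_l\E'_l)$ is a third one. The first term of \eqref{split} is the $t$-th entry of
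$$\mathbb F_lN=\E_lN+\E'_lN-\E_l\E'_lN .$$

By (BG), $\mathrm{row}_l(\mathbb F_{l+4}N-\mathbb F_lN)\prec\nu$. The second terms of \eqref{split}, arranged in a row indexed by $(l,t)$, form a triangular truncation of this row. Moreover $\mathrm{column}_l(D\pi^1_l)\prec\nu'$. So the second terms contribute an operator $\prec\nu\nu'$.

Finally, apply Lemma~\ref{lazy} to each of the three martingales. For instance,
$$\sum_l(\E_lN)D\pi^1_l=\sum_lr_lD\pi^1_l+\sum_jw_j\sum_{l\ge j}v_jD\pi^1_l .$$
The terms of the first sum are orthogonal in $L_2$, so its norm is at most $\delta\nu\|D\|_2$. The second sum is the row $(w_j)$ multiplied by a triangular truncation of the column $(v_jD)$. It is therefore $\prec\delta^{-1}\nu\nu'$.
\end{proof}

\section{Proof of Theorem \ref{trilinear}}\label{proof1}

For $R=(R_1,R_2,R_3)\in(0,\infty)^3$, let $\Theta(R)$ be the supremum of $|\Lambda(x,y,z)|$ over all contractions of ranks at most $R_1,R_2,R_3$. Let $\Theta_\e(R)$ be the largest of the three values of $\Theta$ obtained by multiplying one $R_v$ by $\e$.

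\begin{lem}\label{step}
Let $R_1\le R_2\le R_3$, $0<\e\le1$ and $2\le s<\infty$. Then
$$\Theta(R)\le C_{\e,s}\min\Big(R_1^{\frac12}R_2^{\frac12},\ R_1^{\frac7{12}}R_2^{\frac16}R_3^{\frac14}\Big)\Big(\frac{R_3}{R_1}\Big)^{\frac1s}+4\Theta_\e(R).$$
\end{lem}

\begin{proof}
Rescale the trace so that $R_3=1$, and write $R_2=\rho$ and $R_1=1/K$. Let $y,z$ be contractions of ranks at most $\rho$ and $1$. Let $x$ be $K$ times a contraction of rank at most $1/K$, so that
$$\|x\|_1\le1,\qquad\|x\|_2\le K^{1/2},\qquad\|x\|_{s'}\le K^{1/s}.$$
If the projections $e,e'$ satisfy $\tau(1-e),\tau(1-e')\le\e\rho$, then $y-eye'$ is a sum of two contractions of rank at most $\e\rho$. The same remark applies to $z$, with $\e$ in place of $\e\rho$. Hence it suffices to find such compressions $y'$ of $y$ and $z'$ of $z$ with
$$|\Lambda(x,y',z')|\les\min\big((K\rho)^{1/2},\,H\big)K^{1/s},\qquad H=K^{5/12}\rho^{1/6}\ge1 .$$

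\emph{Case 1: $(K\rho)^{1/2}\le H$.} Apply (C) to $\E^1_k(xx^*)$ at level $K/\e$, and to $\E^3_k(y^*y)$ at level $\rho/\e$. This gives stopping families $q^1$ and $q^3$. Put $q^2_k=1$, $y'=y$ and $z'=q^3_nzq^1_n$. By \eqref{module}, inserting the projections $q^v_k$ at scale $k$ does not change $\Lambda(x,y',z')$. The three constant sequences have sizes at most $(K/\e)^{1/2}$, $(\rho/\e)^{1/2}$, $1$, and energies at most $K^{1/2}$, $\rho^{1/2}$, $1$. Proposition~\ref{sizeenergy} gives $|\Lambda(x,y',z')|\les(K\rho)^{1/2}$.

\emph{Case 2: $H<(K\rho)^{1/2}$.} Put
$$\s_y=HK^{-1/2}\le1,\qquad\s_z=H(K\rho)^{-1/2}\le1 .$$
Apply (C) to $\E^1_k|x^*|$ at level $2/\e$, and to $\E^2_k|x|$ at level $2/(\e\rho)$. Then apply Lemma~\ref{decomp} to $y$ with $\s_y$, starting from the family just obtained at vertex $2$ and from the constant family $1$ at vertex $3$. Finally apply it to $z$ with $\s_z$, starting from the current families at vertices $3$ and $1$. Let $y',z'$ be the two compressions provided by the lemma, and let $q^1,q^2,q^3$ be the final stopping families. The compressions are of the required kind, and
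$$y'=q^2_ky',\qquad z'=q^3_kz'q^1_k\qquad(0\le k\le n).$$
By the polar decomposition of $x$, for every square $S$ of scale $k$,
\begin{equation}\label{sizex}
\|q^1_kx_Sq^2_k\|_\infty\le\big\|q^1_k(\E^1_k|x^*|)q^1_k\big\|_\infty^{1/2}\big\|q^2_k(\E^2_k|x|)q^2_k\big\|_\infty^{1/2}\les\rho^{-1/2}.
\end{equation}

Denote the pieces removed from $y$ by $w_u$, and those removed from $z$ by $\tilde w_t$. Denote the corresponding shrinking sequences by $g^{(i)}$ and $\tilde g^{(i)}$. Set
$$A_u=q^2_{k(u)}\mathsf l(w_u),\quad B_u=w_uq^3_{k(u)},\quad C_t=q^3_{k(t)}\tilde w_t,\quad D_t=\mathsf r(\tilde w_t)q^1_{k(t)} ,$$
and define $b_k=\sum_{k(u)\le k}A_uB_u$ and $h_k=\sum_{k(t)\le k}C_tD_t$. Then
$$q^2_ky'q^3_k=\sum_iq^2_kg^{(i)}_kq^3_k+q^2_kb_kq^3_k,\qquad
z'=\sum_iq^3_k\tilde g^{(i)}_kq^1_k+q^3_kh_kq^1_k .$$
By \eqref{module}, $\sum_k\HH_k(y',z')=\mathrm I+\mathrm{II}+\mathrm{III}-\mathrm{IV}$, where
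\begin{align*}
\mathrm I&=\sum_{i,j}\sum_k\HH_k\big(q^2_kg^{(i)}_kq^3_k,\,q^3_k\tilde g^{(j)}_kq^1_k\big),&
\mathrm{II}&=\sum_k\HH_k(y'q^3_k,h_k)\,q^1_k,\\
\mathrm{III}&=\sum_kq^2_k\,\HH_k(b_kq^3_k,z'),&
\mathrm{IV}&=\sum_kq^2_k\,\HH_k(b_kq^3_k,h_k)\,q^1_k .
\end{align*}
The series of Lemma~\ref{decomp} converge in $L_2$, the operator $x$ is bounded, and $\HH_k$ is continuous from $L_2\times L_2$ to $L_1$. So it is enough to estimate the pairings with $x$ uniformly for finitely many $i,j,u,t$. By Lemma~\ref{decomp} iii), the assumptions of Proposition~\ref{high} then hold with $\nu=\s_y^{-1}$ and $\nu'=\s_z^{-1}$.

Apply Proposition~\ref{sizeenergy} for each pair $(i,j)$, using \eqref{sizex} and Lemma~\ref{decomp} ii). After summation we get
$$|\tau(x\,\mathrm I)|\les1+\s_yK^{1/2}+\s_z(K\rho)^{1/2}\les H .$$

Let $\delta=K^{-1/4}$. We claim that each of $\mathrm{II},\mathrm{III},\mathrm{IV}$ can be written as $U+V$ with
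\begin{equation}\label{UV}
\|U\|_2\les\frac{\delta}{\s_y\s_z}\,,\qquad V\prec\frac1{\delta\s_y\s_z}\,.
\end{equation}
For $\mathrm{II}$ this is case (a) of Proposition~\ref{high}. For $\mathrm{III}$ it is the same case, after taking adjoints and exchanging the vertices $1$ and $2$. For $\mathrm{IV}$ put $G_k=\HH_k(b_kq^3_k,h_k)$. Case (b) and its adjoint version give the claim for $Z=\sum_kG_kq^1_k$ and for $Z'=\sum_kq^2_kG_k$. Now
$$\mathrm{IV}=\sum_{j,l}\pi^2_j\Big(\sum_{k<\min(j,l)}G_k\Big)\pi^1_l
=\sum_{j\ge l}\pi^2_jZ\pi^1_l+\sum_{j<l}\pi^2_jZ'\pi^1_l\,,$$
so the claim follows from (T).

By \eqref{UV}, the pairing of $x$ with each of these three terms is
$$\les\frac{\delta K^{1/2}+\delta^{-1}K^{1/s}}{\s_y\s_z}\les\frac{K^{5/4}\rho^{1/2}}{H^2}\,K^{1/s}=HK^{1/s}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{trilinear}]
Write $R^\gamma=R_1^{\gamma_1}R_2^{\gamma_2}R_3^{\gamma_3}$, and suppose first that $R_1\le R_2\le R_3$. The minimum in Lemma~\ref{step} is at most the geometric mean of its two entries with weights $\frac17$ and $\frac67$, which is $R_1^{4/7}R_2^{3/14}R_3^{3/14}$. Hence this minimum is at most $R^\beta$ for each vertex $\beta$ of $\mathfrak H$, and so for every $\beta\in\mathfrak H$.

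Fix $\gamma\in\mathfrak H$. Choose $s$ so large that $\gamma$ stays in $\mathfrak H$ whenever one coordinate is increased and another is decreased by $1/s$. Then the lemma gives
$$\Theta(R)\le C_{\e,s}R^\gamma+4\Theta_\e(R).$$
Cyclic permutations and adjoints allow us to reorder the three edges, so this inequality holds for every $R$. The number $\Phi=\sup_R\Theta(R)/R^\gamma$ is finite, because $\Theta(R)\le8^n\min_vR_v$. It satisfies $\Phi\le C_{\e,s}+4\e^{\min_v\gamma_v}\Phi$. Choosing $\e$ small in terms of $\gamma$, we get $\Theta(R)\les R^\gamma$. Applying this at points near $\gamma$, we find $c>0$ such that
\begin{equation}\label{restricted}
\Theta(R)\les R^\gamma\Big(\frac{\min_vR_v}{\max_vR_v}\Big)^c .
\end{equation}

Now let $\gamma_v=1/p_v$ and $x_v\in\A$, with polar decomposition $x_v=u_v|x_v|$. Put $\mu_{v,j}=\mu_{2^j}(x_v)$. Then
$$x_v=\sum_{j\in\Z}u_v\big[(|x_v|-\mu_{v,j+1})_+-(|x_v|-\mu_{v,j})_+\big].$$
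The $j$-th term has norm at most $\mu_{v,j}$ and rank at most $2^{j+1}$. By \eqref{restricted} and H\"older's inequality for sequences,
$$|\Lambda(x_1,x_2,x_3)|\les\sum_{j_1,j_2,j_3}2^{-c(\max j_v-\min j_v)}\prod_v2^{j_v/p_v}\mu_{v,j_v}\les\prod_v\|x_v\|_{p_v}.\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{walsh}}\label{proof2}

Let $(\mathrm w_j)_{j\ge0}$ be the Walsh-Paley system, so that $\mathrm w_i\mathrm w_j=\mathrm w_{i\oplus j}$, where $\oplus$ is binary addition without carries. Let $W_Nf=\sum_{j<N}\widehat f(j)\mathrm w_j$. In this section, $\tau$ is the normalized trace of $L_\infty[0,1)\overline\otimes\mathcal R$.

Let $n$ be a power of $2$. Choose matrix units $(e_{kj})_{0\le k,j<n}$ of a unital copy of $M_n$ in $\mathcal R$, and a Hadamard matrix $(\epsilon_{kj})$. Put
$$N_j^-=4^n+j2^n,\qquad N_j=N_j^-+\sum_{k:\ \epsilon_{kj}=1}2^k,\qquad N_j^+=N_j^-+2^n,$$
and
$$f_n=\frac1{\sqrt n}\sum_{k,j}\mathrm w_{2^k}\mathrm w_{N_j}e_{kj},\qquad
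U_n=\frac1{\sqrt n}\sum_{k,j}\epsilon_{kj}\mathrm w_{2^k}\mathrm w_{N_j}e_{kj}.$$
The operator $U_n$ is unitary. At each point $f_n$ is a matrix of rank one and norm $\sqrt n$, so $\|f_n\|_p=n^{1/2-1/p}$. Hence $f=\sum_{n=2,4,8,\dots}f_n$ belongs to $L_p$ for all $p<2$.

The frequencies of $f_n$ lie in $[4^n,2\cdot4^n)$. The frequency $N_j\oplus2^k$ lies in $[N_j^-,N_j^+)$, and it is less than $N_j$ exactly when $\epsilon_{kj}=1$. Thus
\begin{equation}\label{osc}
\big(2W_{N_j}-W_{N_j^-}-W_{N_j^+}\big)f=U_ne_{jj}.
\end{equation}
Let $e$ be any projection, and put $a_j=e_{jj}U_n^*eU_ne_{jj}$ and $b_j=e_{jj}ee_{jj}$. Since $\tau((e_{jj}-a_j)(e_{jj}-b_j))\ge0$, we have
$$\max_j\|eU_ne_{jj}e\|_\infty\ge\sum_j\tau\big(eU_ne_{jj}e\cdot e_{jj}U_n^*\big)=\sum_j\tau(a_jb_j)\ge2\tau(e)-1 .$$
This holds for every $n$. By \eqref{osc}, if $\tau(e)>1/2$, the sequence $e(W_Nf)e$ is not Cauchy in the operator norm. This proves the theorem.\qed

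\begin{rk}
The only geometric input of Section~\ref{size} is \eqref{four}. It also holds for the maximal dyadic cubes in the set $\{a_1\oplus a_2<a_3\}$, which describes Walsh partial sums. The two systems part ways in Lemma~\ref{row}, where we used that the projections $\sT_{k,t}$ correspond to half-lines.
\end{rk}

\section{Applications to tori}

We pass from matrices to functions by Toeplitz compression, as in \cite{NR,CKV}. Suppose for the moment that $\tau$ is finite. For $f\in L_\infty(\T)\overline\otimes\M$ let
$$T_Lf=\big(\widehat f(j-j')\big)_{0\le j,j'<L}\in M_L\otimes\M ,$$
where $M_L$ carries its normalized trace $\mathrm{tr}$. The map $T_L$ is unital, completely positive and trace preserving. So it is contractive on every $L_p$, and so are its matrix amplifications. For trigonometric polynomials, counting indices gives
\begin{equation}\label{toeplitz}
\lim_{L\to\infty}(\mathrm{tr}\otimes\tau)(T_Lf\,T_Lg\,T_Lh)=\int_\T\tau(fgh).
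\end{equation}

\begin{proof}[Proof of Theorem~\ref{main}]
The triple $(\frac1p,\frac1{2p'},\frac1{2p'})$ belongs to $\mathfrak H$ for $7/4<p<\infty$, and $(\frac1p,\frac12-\frac1p,\frac12)$ belongs to $\mathfrak H$ for $2<p<\infty$. Let $(\frac1p,\frac1{p_2},\frac1{p_3})$ be either of them.

First let $d=1$ and $\Pi_Nf=\sum_{j\le N}\widehat f(j)z^j$. We claim that
\begin{equation}\label{onedim}
\Big|\sum_{i=1}^r\int_\T\tau\big((\Pi_{N_i}f)\,b_ic_i\big)\Big|\les\|f\|_p\,\|\mathrm{row}(b_i)\|_{p_2}\|\mathrm{column}(c_i)\|_{p_3}.
\end{equation}
Each $\Pi_N$ is bounded on $L_p$, since $L_p(\M)$ is a UMD space. By density, we may therefore assume that $f,b_i,c_i$ are trigonometric polynomials with coefficients in $e\M e$, where $\tau(e)<\infty$. In $M_L\otimes e\M e\otimes M_r$ take
$$x=T_Lf\otimes e_{11},\qquad y=\sum_iT_Lb_i\otimes e_{1i},\qquad z=\sum_iT_Lc_i\otimes e_{i1},$$
with the gradings
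$$P^1_{-j}=P^2_j=e_{jj}\otimes e\otimes1,\qquad P^3_N=\sum_{N_i=N}1\otimes e\otimes e_{ii}.$$
Then $\Lambda(x,y,z)=\sum_i(\mathrm{tr}\otimes\tau)(T_L(\Pi_{N_i}f)\,T_Lb_i\,T_Lc_i)$. Theorem~\ref{trilinear} and \eqref{toeplitz} give \eqref{onedim}. By \eqref{dual}, both maximal inequalities hold for $(\Pi_N)$.

For cubic sums we use Fefferman's reduction \cite{F71}. Partition $\Z^d$ into $2d$ cones, according to the first index $i$ with $|m_i|=|m|_\infty$ and to whether $m_i\ge0$. Each cone is a finite intersection of rational half-spaces. Its Fourier projection is thus a product of Riesz projections, and is bounded on $L_p(\N)$. On functions with spectrum in one cone, $S_N$ acts as $\Pi_N$ in the variable $z_i$ or $\bar z_i$. The one-dimensional result, with $L_\infty(\T^{d-1})\overline\otimes\M$ in place of $\M$, now gives the maximal inequalities.

For a trigonometric polynomial $f$, the sequence $(S_Nf-f)_N$ is finitely supported. So for general $f$ it lies in the closure of the finitely supported sequences in $L_p(\ell_\infty)$, and also in $L_p(\ell^c_\infty)$ if $p>2$. Such sequences tend to zero b.a.u.\ and a.u., respectively \cite{DJ,JX07}.
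\end{proof}

Theorem~\ref{trilinear} also applies to the bilinear Hilbert transform
$$\mathcal B(f,g)(z)=\sum_{j,j'\in\Z}\operatorname{sgn}(j-j')\,\widehat f(j)\widehat g(j')z^{j+j'} .$$

\begin{cor}
Let $d=1$ and $(\frac1{p_1},\frac1{p_2},\frac1{p_3})\in\mathfrak H$. Then $\mathcal B$ extends to a bounded map from $L_{p_1}(\N)\times L_{p_2}(\N)$ to $L_{p_3'}(\N)$.
\end{cor}

\begin{proof}
Reduce to trigonometric polynomials and a finite trace as above. Apply Theorem~\ref{trilinear} to $T_Lf,T_Lg,T_Lh$, assigning to $e_{ii}$ the indices $i,-2i,i$ in the three gradings. As in \eqref{toeplitz}, the limit is the form with symbol $\un_{j\ge j'}$. The opposite indices give $\un_{j\le j'}$, and we subtract.
\end{proof}

The Banach-valued theorems of \cite{AU,DLMV} do not cover this statement. For values in $L_{p_v}(\M)$ they require $\sum_v1/\max(p_v,p_v')>1$, which no H\"older triple satisfies; see the discussion in \cite[Section~5]{CKV}.

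\section{Applications to quantum tori}

Let $\theta$ be a real skew symmetric $d\times d$ matrix. The quantum torus $\T^d_\theta$ is generated by unitaries $U_1,\dots,U_d$ with $U_kU_j=e^{2\pi\mathrm i\theta_{kj}}U_jU_k$. Its tracial state $\tau$ vanishes on $U^m=U_1^{m_1}\cdots U_d^{m_d}$ for $m\ne0$. For $x\in L_1(\T^d_\theta)$ put
$$\widehat x(m)=\tau((U^m)^*x),\qquad S_Nx=\sum_{|m|_\infty\le N}\widehat x(m)U^m .$$

\begin{thm}\label{quantum}
Let $7/4<p<\infty$ and $x\in L_p(\T^d_\theta)$. Then
$$\|(S_Nx)_{N\ge0}\|_{L_p(\ell_\infty)}\le C_{p,d}\|x\|_p$$
with a constant independent of $\theta$, and $S_Nx\to x$ b.a.u. If $p>2$, the same inequality holds in $L_p(\ell_\infty^c)$, and $S_Nx\to x$ a.u.
\end{thm}

\begin{proof}
We use the transference of \cite{CXY}, as in \cite{XXX}. The assignment $U^m\mapsto z^mU^m$ extends to a trace preserving $*$-homomorphism $x\mapsto\tilde x$ from $\T^d_\theta$ into $L_\infty(\T^d)\overline\otimes\T^d_\theta$. It commutes with $S_N$ and preserves the $L_p$-norms of operators, rows and columns. By \eqref{dual}, each maximal norm of $(S_Nx)$ is at most the corresponding norm of $(S_N\tilde x)$. The inequalities now follow from Theorem~\ref{main}. Convergence follows from the density of polynomials, as before.
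\end{proof}

\begin{thebibliography}{99}

\bibitem{AU} A. Amenta and G. Uraltsev, The bilinear Hilbert transform in UMD spaces, \emph{Math. Ann.} 378 (2020).

\bibitem{Ca} L. Carleson, On convergence and growth of partial sums of Fourier series, \emph{Acta Math.} 116 (1966).

\bibitem{CKV} M. Caspers, A. Krishnaswamy-Usha and G. Vos, Multilinear transference of Fourier and Schur multipliers acting on non-commutative $L_p$-spaces, arXiv:2206.00549.

\bibitem{CXY} Z. Chen, Q. Xu and Z. Yin, Harmonic analysis on quantum tori, \emph{Comm. Math. Phys.} 322 (2013).

\bibitem{Cu} I. Cuculescu, Martingales on von Neumann algebras, \emph{J. Multivariate Anal.} 1 (1971).

\bibitem{DJ} A. Defant and M. Junge, Maximal theorems of Menchoff-Rademacher type in non-commutative $L_q$-spaces, \emph{J. Funct. Anal.} 206 (2004).

\bibitem{DLMV} F. Di Plinio, K. Li, H. Martikainen and E. Vuorinen, Banach-valued multilinear singular integrals with modulation invariance, \emph{Int. Math. Res. Not.} (2022).

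\bibitem{DDPS} P. Dodds, T. Dodds, B. de Pagter and F. Sukochev, Lipschitz continuity of the absolute value and Riesz projections in symmetric operator spaces, \emph{J. Funct. Anal.} 148 (1997).

\bibitem{F71} C. Fefferman, On the convergence of multiple Fourier series, \emph{Bull. Amer. Math. Soc.} 77 (1971).

\bibitem{F73} C. Fefferman, Pointwise convergence of Fourier series, \emph{Ann. of Math.} 98 (1973).

\bibitem{HWW} G. Hong, S. Wang and X. Wang, Pointwise convergence of noncommutative Fourier series, arXiv:1908.00240.

\bibitem{Hu} R. Hunt, On the convergence of Fourier series, in \emph{Orthogonal Expansions and their Continuous Analogues}, Southern Illinois Univ. Press, 1968.

\bibitem{HL} T. Hyt\"onen and M. Lacey, Pointwise convergence of vector-valued Fourier series, \emph{Math. Ann.} 357 (2013).

\bibitem{Ju} M. Junge, Doob's inequality for non-commutative martingales, \emph{J. Reine Angew. Math.} 549 (2002).

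\bibitem{JX03} M. Junge and Q. Xu, Noncommutative Burkholder/Rosenthal inequalities, \emph{Ann. Probab.} 31 (2003).

\bibitem{JX07} M. Junge and Q. Xu, Noncommutative maximal ergodic theorems, \emph{J. Amer. Math. Soc.} 20 (2007).

\bibitem{KTZ} V. Kova\v{c}, C. Thiele and P. Zorin-Kranich, Dyadic triangular Hilbert transform of two general functions and one not too general function, \emph{Forum Math. Sigma} 3 (2015).

\bibitem{LT97} M. Lacey and C. Thiele, $L^p$ estimates on the bilinear Hilbert transform for $2<p<\infty$, \emph{Ann. of Math.} 146 (1997).

\bibitem{LT00} M. Lacey and C. Thiele, A proof of boundedness of the Carleson operator, \emph{Math. Res. Lett.} 7 (2000).

\bibitem{Mei} T. Mei, Operator valued Hardy spaces, \emph{Mem. Amer. Math. Soc.} 188 (2007).

\bibitem{NR} S. Neuwirth and \'E. Ricard, Transfer of Fourier multipliers into Schur multipliers and sumsets in a discrete group, \emph{Canad. J. Math.} 63 (2011).

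\bibitem{OA1} OpenAI, The maximal triangular Hilbert transform at the symmetric point, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{OA2} OpenAI, An $L^3$ bound for the dyadic triangular Hilbert form, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{Pi} G. Pisier, Non-commutative vector valued $L_p$-spaces and completely $p$-summing maps, \emph{Ast\'erisque} 247 (1998).

\bibitem{PX} G. Pisier and Q. Xu, Non-commutative martingale inequalities, \emph{Comm. Math. Phys.} 189 (1997).

\bibitem{Sj} P. Sj\"olin, An inequality of Paley and convergence a.e. of Walsh-Fourier series, \emph{Ark. Mat.} 7 (1969).

\bibitem{XXX} R. Xia, X. Xiong and Q. Xu, Characterizations of operator-valued Hardy spaces and applications to harmonic analysis on quantum tori, \emph{Adv. Math.} 291 (2016).

\end{thebibliography}

\end{document}
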